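\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fo}{\mathfrak o}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\cs}{cs}

\title[$C^*$-blocks and toric spectra]{$C^*$-blocks and toric spectra for algebraic actions of $p$-adic groups}
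\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a reductive $p$-adic group. Harish-Chandra's Plancherel formula spreads the regular representation of $G$ over compact tori of unitarily induced representations, and the known descriptions of the reduced $C^*$-algebra start from those tori. We prove that the same picture holds for $L^2(X)$, where $X$ is an arbitrary smooth algebraic $G$-variety, and for all restrictions and tensor products of irreducible unitary representations of reductive groups. In each Bernstein component the spectrum is carried by finitely many compact tori, the multiplicity is constant along each torus, and the Plancherel densities are rational functions. We then describe the blocks of the associated $C^*$-algebras, and show that the relative discrete series of any algebraic homogeneous space come in toric families, as Sakellaridis and Venkatesh predicted for spherical varieties.
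\end{abstract}

\maketitle

\section{Introduction}

\subsection*{The unitary dual and its toric families}
Let $F$ be a finite extension of $\Q_p$, with ring of integers $\fo$ and residue field of order $q$, and let $\psi$ be a nontrivial additive character of $F$. Bold letters will denote algebraic varieties over $F$, and italic letters their sets of $F$-points. Smooth varieties are assumed to have pure dimension.

Let $\mathbf G$ be a connected reductive group, and let $\widehat G$ be the unitary dual of $G$. The group $G$ is of type~I \cite{BernsteinI}. A unitary representation $\Pi$ of $G$ on a separable Hilbert space is therefore determined by a measure class on $\widehat G$ and a multiplicity function. The support of the measure class is the spectrum of the $C^*$-algebra $C^*_\Pi(G)$ generated by the operators $\Pi(h)$, $h\in\mathcal C_c^\infty(G)$.

Consider a parabolic subgroup $P=MN$. Write $\cX(M)$ for the complex torus of unramified characters of $M$, and $\cX_u(M)$ for its unitary part. Let $\sigma$ be an irreducible unitary representation of $M$, tempered or not, and let $D$ be a closed connected subgroup of $\cX_u(M)$, possibly trivial. For $\chi\in D$, put $\pi_\chi=\Ind_P^G(\sigma\otimes\chi)$, with normalized induction.

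\begin{defi}
The triple $\Theta=(M,\sigma,D)$ is a \emph{toric family} if $\pi_\chi$ is irreducible for almost every $\chi\in D$. In that case, $\nu_\Theta$ denotes the image on $\widehat G$, under $\chi\mapsto\pi_\chi$, of the Haar probability measure of $D$.
\end{defi}

All members of a toric family lie in one Bernstein component. By a \emph{rational function} on $D$ we mean a quotient of two trigonometric polynomials.

\subsection*{The regular representation}
Harish-Chandra's Plancherel formula \cite{Waldspurger} decomposes $L^2(G)$ along toric families, in which $\sigma$ is a discrete series representation and $D=\cX_u(M)$. Each Bernstein component contains finitely many of them, and the Plancherel densities are rational. Plymen \cite{Plymen} deduced that $C^*_r(G)$ is a direct sum of blocks, each an algebra of operator-valued functions on a compact torus.

The finer study of these blocks was guided by Wassermann's theorem on real groups \cite{Wassermann}. Afgoustidis and Aubert \cite{AA} showed that a block is Morita equivalent to a twisted crossed product when its $R$-groups satisfy a compatibility condition, and found out when the condition holds for classical groups. Clare and Crisp \cite{CC} have since described every block, and Solleveld \cite{Solleveld} has proved the formula for the $K$-theory conjectured by Aubert, Baum, Plymen and himself. The geometry of the tempered dual is thus well understood. It is natural to ask whether this geometry is peculiar to the regular representation, or whether it also governs the other unitary representations met in harmonic analysis.

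\subsection*{Other representations: previous work}
The main examples are the spaces $L^2(G/H)$ and the restrictions to $G$ of irreducible representations of larger groups. Their spectra need not be tempered, and the first difficulty is to show that there are any tori at all.

Bernstein \cite{BernsteinS} bounded the growth of the eigenfunctions that can contribute to $L^2(G/H)$. Sakellaridis and Venkatesh \cite{SV} developed a scattering theory for wavefront spherical varieties of split groups. Their Plancherel decomposition assumes that the relative discrete series move in toric families when the central character varies. This is the subject of their Discrete Series Conjecture \cite[Conjecture 9.4.6]{SV}, which they verify for many varieties. Delorme \cite{Delorme} obtained the Plancherel decomposition of symmetric spaces, and real spherical spaces are treated in \cite{DKKS}. All these decompositions rest on the geometry at infinity of spherical varieties.

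Beyond the spherical case, Clozel \cite{Clozel} observed that Arthur's conjectures would severely constrain the spectra of induced and restricted representations. Venkatesh \cite{Venkatesh} established such constraints for Levi subgroups and tensor products of $\mathrm{GL}(n)$, where the unitary dual is known. For a general algebraic subgroup $H$, we know of no earlier result that excludes singular continuous spectrum in $L^2(G/H)$, or a continuum of complementary series.

\subsection*{Our results}
We shall prove that the qualitative part of Harish-Chandra's theorem requires no hypothesis on the space.

\begin{theo}\label{main}
Let $\Pi$ be one of the following unitary representations of $G$, or a tensor product of finitely many of them:
\begin{enumerate}[\upshape(a)]
\item the space $L^2(X)$ of square-integrable half-densities on $X$, where $\mathbf X$ is a smooth $\mathbf G$-variety;
\item the representation $\Ind_H^G\big((\xi\circ\theta)\otimes(\psi\circ\ell)\big)$, where $\mathbf H\subset\mathbf G$ is any algebraic subgroup, $\theta\colon\mathbf H\to\mathbf R$ and $\ell\colon\mathbf H\to\mathbf G_a$ are algebraic homomorphisms, $\mathbf R$ is connected reductive, and $\xi\in\widehat R$;
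\item the restriction to $G$ of an irreducible unitary representation of $G'$, where $\mathbf G'\supset\mathbf G$ is connected reductive.
\end{enumerate}
Then there are a countable set $\mathcal T(\Pi)$ of toric families and numbers $m_\Theta\in\{1,2,\dots,\infty\}$ such that
\begin{equation}\label{decomp}
\Pi\ \simeq\ \bigoplus_{\Theta\in\mathcal T(\Pi)} m_\Theta\int^\oplus_{\widehat G}\pi\,d\nu_\Theta(\pi),
\end{equation}
with the following properties.
\begin{enumerate}[\upshape(1)]
\item The measures $\nu_\Theta$ are mutually singular.
\item Each Bernstein component contains only finitely many families of $\mathcal T(\Pi)$.
\item For $u,v$ in a dense subspace and $\Theta=(M,\sigma,D)\in\mathcal T(\Pi)$, the density $\chi\mapsto\langle u(\pi_\chi),v(\pi_\chi)\rangle$ agrees almost everywhere on $D$ with a bounded rational function.
\end{enumerate}
The subspace in \textup{(3)} contains the locally constant, compactly supported half-densities in case \textup{(a)}, and the $G'$-smooth vectors in case \textup{(c)}.
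\end{theo}

In particular, in each Bernstein component, $\Pi$ has only finitely many classes of irreducible subrepresentations, and the real part of the cuspidal support takes only finitely many values on the spectrum.

The theorem leads to a description of $C^*_\Pi(G)$. Given a Bernstein component $\fs$, let $\mathcal O_\fs$ be the disjoint union of the tori $D$ of those families in $\mathcal T(\Pi)$ that lie in $\fs$. A point $x\in\mathcal O_\fs$ determines an induced representation $(\pi_x,\cH_x)$. In the compact picture, $\cH_x$ is constant on each torus. Write $\mathcal C(\mathcal O_\fs,\mathfrak K)$ for the algebra of norm-continuous fields of compact operators on these spaces.

\begin{theo}\label{blocks}
For $\Pi$ as in Theorem \ref{main}, the Fourier transform $h\mapsto(\pi_x(h))_x$ induces an isomorphism of $C^*_\Pi(G)$ onto the $C^*$-algebraic direct sum of the blocks
\[
C^*_\Pi(G;\fs)=\big\{f\in\mathcal C(\mathcal O_\fs,\mathfrak K)\ :\ Af(x)=f(y)A\ \text{ for all $x,y$ and all } A\in\Hom_G(\pi_x,\pi_y)\big\}.
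\]
The spectrum of $C^*_\Pi(G;\fs)$ consists of the irreducible summands of the $\pi_x$, $x\in\mathcal O_\fs$.
\end{theo}

For $\Pi=L^2(G)$, the intertwining operators are spanned by the standard ones, and one recovers the fixed-point algebras of \cite{Plymen} on which \cite{AA,CC} are built.

Our last main statement concerns discrete series. Let $\mathbf X=\mathbf G/\mathbf H$, and let $\mathbf Z$ be a central torus of $\mathbf G$ with $\mathbf Z\cap\mathbf H=1$. Any torus of $\mathbf G$-automorphisms of $\mathbf X$ fits this setting, once $\mathbf G$ is replaced by $\mathbf G\times\mathbf Z$. We have $L^2(X)=\int^\oplus_{\widehat Z}L^2(X,\omega)\,d\omega$. Let $L^2(X)_{\mathrm{disc}}$ be the direct integral of the discrete parts of the representations $L^2(X,\omega)$.

\begin{coro}\label{discrete}
The representation $L^2(X)_{\mathrm{disc}}$ is the sum of those terms of \eqref{decomp} for which the restriction map $D\to\cX_u(Z)$ is surjective with finite kernel.
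\end{coro}

For spherical $\mathbf X$, this is the decomposition into toric families predicted by the Discrete Series Conjecture. Sakellaridis and Venkatesh also expect a single pair $(M,D)$ to serve for all the families. We do not prove that refinement: we obtain finitely many pairs for each Bernstein component. More generally, our method does not tell which families occur in a given $\Pi$.

\subsection*{On constructible representations}
We deduce Theorem \ref{main} from one property of matrix coefficients. Following Denef \cite{Denef}, we use \emph{constructible functions}, which are built from valuations of semi-algebraic functions and from $\psi$ (see \S\ref{sec:constr}).

\begin{defi}\label{def:rep}
Let $\mathbf H$ be a linear algebraic group. A unitary representation $(\Pi,\cH)$ of $H$ is \emph{constructible} if
\begin{enumerate}[(i)]
\item there is a dense subspace $\cV\subset\cH$ such that $g\mapsto\langle\Pi(g)u,v\rangle$ is constructible for all $u,v\in\cV$;
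\item there is a positive injective trace-class operator $Q$ on $\cH$ such that $g\mapsto\Tr(\Pi(g)Q)$ is constructible.
\end{enumerate}
\end{defi}

\begin{theo}\label{general}
Every constructible unitary representation $\Pi$ of $G$ has a decomposition \eqref{decomp} with properties \textup{(1)--(3)}. In \textup{(3)}, one can take the span of $\Pi(\mathcal C_c^\infty(G))\cV$.
\end{theo}

Part \ref{part1} proves this theorem. The Bernstein centre is an algebra of Laurent polynomials, and we first show that the moments of its spectral measures are constructible functions on a lattice (\S\ref{sec:centre}). This already rules out an interval of complementary series for $\mathrm{SL}(2)$: the moments $(b^n-a^n)/n$ of $dt/t$ on $[a,b]$, for instance, are not constructible. The central step is \S\ref{sec:measures}, where we show that a measure with constructible moments, carried by Hermitian parameters, is a finite sum of rational densities on compact tori. In \S\ref{sec:families} we lift those tori to the unitary dual. Part \ref{part2} checks that the representations of Theorem \ref{main} are constructible, and draws the consequences.

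The integration theory we use is due to Denef \cite{Denef}, Cluckers and Loeser \cite{CL}, and Cluckers, Gordon and Halupczok \cite{CGH1,CGH2}. For spherical Hecke algebras, a constructibility statement close to our Proposition \ref{centre} was proved by Casselman, Cely and Hales \cite{CCH}. The compact tori of \S\ref{sec:measures} are defined in the same way as the tempered forms of residual cosets in Opdam's work \cite{Opdam}.

\part{Toric structure in the presence of constructible coefficients}\label{part1}

\section{Constructible functions}\label{sec:constr}

\subsection{Definable sets}
We view the field $F$, the ordered group $\Z$ and the valuation as a two-sorted structure. A subset of $F^n\times\Z^r$ is \emph{definable} if it is given by a first-order formula with parameters, and a map is definable if its graph is. Affine charts make the set of $F$-points of a variety into a definable set, and its compact open subsets are definable. We identify lattices with $\Z^r$.

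An \emph{exponential polynomial} on $\Z^r$ is a linear combination of functions $n\mapsto\prod_i n_i^{d_i}c_i^{n_i}$, with $d_i\in\N$ and $c_i\in\C^\times$. We call the $c_i$ its \emph{bases}.

\begin{defi}
A function on a definable set $Y$ is \emph{constructible} if it is a finite sum of functions
$y\mapsto E(\alpha(y))\,\psi(f(y))$, where $\alpha\colon Y\to\Z^r$ and $f\colon Y\to F$ are definable and $E$ is an exponential polynomial.
\end{defi}

Constructible functions form an algebra, stable under pull-back by definable maps. It contains the characteristic functions of definable sets, and $|f|^s$ for $f$ definable and $s>0$. We shall use three known facts.

\begin{enumerate}[(D1)]
\item A definable surjection between subsets of $F^n$ and $F^m$ has a definable section \cite{vdD}.
\item Every definable subset of $Y\times\Z^k$ is the inverse image of a Presburger subset of $\Z^s\times\Z^k$ under a map $(y,n)\mapsto(\beta(y),n)$, with $\beta$ definable. Every definable map $Y\times\Z^k\to F$ agrees, on each part of a finite definable partition, with a definable function of $y$ alone.
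\item If $U\subset Y\times\fo^m$ and $f\colon U\to F$ are definable, then $y\mapsto\int_{U_y}\psi(f(y,x))\,dx$ is constructible, with bases in $q^\Z$. See \cite[Theorem 3.2.1]{CGH1} and \cite[Theorem 4.1.1]{CGH2}; the case $f=0$ goes back to \cite{Denef}.
\end{enumerate}
Property (D2) comes from the elimination of quantifiers over $F$, see \cite{Macintyre} and \cite[\S5]{CGH2}. For its second assertion, note that a quantifier-free formula can single out an element of $F$ only if that element is a root of one of the nonzero polynomials in the formula; those roots do not depend on $n$, and are listed by (D1).

\subsection{Summation and integration}
Since we allow arbitrary complex bases, we include the proofs of the stability properties.

\begin{lemm}\label{sum}
Let $\varphi$ be constructible on $Y\times\Z^k$, with $\sum_n|\varphi(y,n)|<\infty$ for every $y$. Then $y\mapsto\sum_n\varphi(y,n)$ is constructible.
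\end{lemm}

\begin{proof}
By Fubini's theorem we may take $k=1$. By (D2), we can write
\[
\varphi(y,n)=\sum\nolimits_j\psi(f_j(y))\,E_j\big(\alpha(\beta(y),n)\big),
\]
where $\beta\colon Y\to\Z^s$ is definable and $\alpha$ is a Presburger function. Cell decomposition \cite[Theorem~1]{Cluckers} partitions $\Z^s\times\Z$ into finitely many sets $\{(b,n_0+Nl): b\in B,\ l\in I(b)\}$, on which $\alpha=\alpha_0(b)+l\alpha_1$ with $\alpha_1$ a constant integer vector. Here $I(b)$ is a nonempty interval, each end of which is infinite or is a Presburger function of $b$. On the inverse image of such a set,
\[
\varphi(y,n_0+Nl)=\sum\nolimits_{(d,c)}\varphi_{d,c}(y)\,l^dc^l,
\]
with distinct pairs $(d,c)$ and constructible coefficients. Choose polynomials $P_{d,c}$ such that $l^dc^l=P_{d,c}(l+1)c^{l+1}-P_{d,c}(l)c^l$. The sum over $l$ then telescopes, and a finite end contributes a constructible function of $y$. If the interval is unbounded above, then $\varphi\to0$ as $l\to+\infty$. This forces $\varphi_{d,c}(y)=0$ for $|c|\geq1$, so that end contributes zero. The same holds at $-\infty$.
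\end{proof}

Let $\mathbf X$ be smooth of dimension $n\geq1$. Cover it by finitely many Zariski open sets with \'etale maps to $\mathbf A^n$. The fibres of these maps have bounded size. Repeated use of (D1) therefore partitions $X$ into finitely many definable pieces, on each of which one of the maps is injective. After refining the partition, inverting some coordinates and applying affine maps, we can make the images disjoint and contained in $\fo^n$. This gives a definable injection
\begin{equation}\label{chart}
X\hookrightarrow\fo^n .
\end{equation}
Let $dx$ be the finite measure on $X$ induced by Haar measure. On each piece it is the absolute value of a nowhere vanishing algebraic volume form. So it lies in the canonical measure class, and it has a constructible density with respect to any other such form. If $n=0$, let $dx$ be the counting measure.

\begin{lemm}\label{int}
Let $\varphi$ be constructible on $Y\times X$, with $\varphi(y,\cdot)$ integrable for every $y$. Then $y\mapsto\int_X\varphi(y,x)\,dx$ is constructible. The same is true for integration against a Haar measure of a linear algebraic group.
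\end{lemm}

\begin{proof}
Write $\varphi=\sum_jE_j(\alpha)\psi(f_j)$ with a single map $\alpha\colon Y\times X\to\Z^r$. The function
\[
(y,n)\longmapsto\int_{\alpha(y,x)=n}\varphi(y,x)\,dx=\sum_jE_j(n)\int_{\alpha(y,x)=n}\psi(f_j(y,x))\,dx
\]
is constructible by (D3), and it is absolutely summable in $n$. Apply Lemma \ref{sum}. A Haar measure has a constructible density with respect to $dx$, which gives the last assertion.
\end{proof}

\subsection{Constructible functions on a lattice}\label{sec:lattice}
Let $\Lambda$ be a lattice and $T=\Hom(\Lambda,\C^\times)$. For $\lambda\in\Lambda$, write $x^\lambda$ for the function $t\mapsto t(\lambda)$. The algebra $\C[T]=\C[\Lambda]$ acts on functions $m\colon\Lambda\to\C$ by $(x^\beta m)(\lambda)=m(\lambda+\beta)$. A \emph{binomial} is an element $x^\beta-c$ with $\beta\neq0$ and $c\neq0$. The \emph{moments} of a compactly supported complex measure $\mu$ on $T$ are
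\[
\widehat\mu(\lambda)=\int x^\lambda\,d\mu .
\]
They satisfy $\widehat{f\mu}=f\widehat\mu$ for $f\in\C[T]$.

\begin{lemm}\label{binom}
If $m$ is constructible on $\Lambda$, there is a product $b$ of binomials such that $bm$ has finite support.
\end{lemm}

\begin{proof}
By (D2), $m=E\circ\alpha$, with $\alpha$ a Presburger function and $E$ an exponential polynomial. The graph of $\alpha$ is a finite disjoint union of translates of monoids with linearly independent generators \cite{ES}, \cite[Theorem 2]{Cluckers}. Since the graph projects injectively to $\Lambda$, the projections of these generators remain independent. So $m$ is a linear combination of functions supported on a set $\lambda_0+\N\beta_1+\dots+\N\beta_k$, with independent $\beta_i$, and given there by
\[
\lambda_0+\textstyle\sum_i n_i\beta_i\ \longmapsto\ \prod_in_i^{d_i}c_i^{n_i}.
\]
The element $\prod_i(x^{\beta_i}-c_i)^{d_i+1}$ turns such a function into one of finite support. Take for $b$ the product of these elements.
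\end{proof}

\begin{lemm}\label{fourier}
Let $C\subset T$ be a coset of a compact connected subgroup, with invariant probability measure $dt$. Let $g\in\C[T]$, and let $b$ be a product of binomials without zeros on $C$. Then $(g/b)\,dt$ has constructible moments.
\end{lemm}

\begin{proof}
Fix $t_0\in C$. The moments of $dt$ equal $x^\lambda(t_0)$ on a sublattice and vanish elsewhere, so they are constructible. Consider a factor $x^\beta-c$ of $b$. Either it is a nonzero constant on $C$, or $x^\beta$ maps $C$ onto a circle of radius different from $|c|$. In the second case $(x^\beta-c)^{-1}$ is, on $C$, the sum of a normally convergent geometric series in $x^{\beta}$ or $x^{-\beta}$. The $\lambda$-th moment of $(g/b)\,dt$ is therefore an absolutely convergent sum, over $n\in\N^k$, of a constructible function of $(\lambda,n)$. Apply Lemma \ref{sum}.
\end{proof}

\section{Constructibility of the Bernstein centre}\label{sec:centre}

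\subsection{Matrix coefficients}
For a Levi subgroup $M$, let $M^1$ be the common kernel of its unramified characters, and put $\Lambda_M=M/M^1$. Thus $\cX(M)=\Hom(\Lambda_M,\C^\times)$. The projection $M\to\Lambda_M$ is given by valuations of algebraic characters, and is definable. If $L\subset M$ is a smaller Levi subgroup, then $\Lambda_L\to\Lambda_M$ is onto, and we view $\cX(M)$ as a subtorus of $\cX(L)$.

Fix a special maximal compact subgroup $K_0$, and a parabolic subgroup $P=MN$. By (D1), we can write $g=n(g)m(g)\kappa(g)\in NMK_0$ with definable maps $n,m,\kappa$. Let $H_P(g)$ be the image of $m(g)$ in $\Lambda_M$.

Let $\sigma$ be an irreducible smooth representation of $M$. Realize $\pi_\chi=\Ind_P^G(\sigma\otimes\chi)$, for $\chi\in\cX(M)$, by right translation, and restrict the functions to $K_0$. For a smooth vector $u$, and a smooth vector $\tilde u$ of the contragredient, we have
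\begin{equation}\label{coef}
\langle\pi_\chi(g)u,\tilde u\rangle=\int_{K_0}\chi(H_P(kg))\,\Phi(k,g)\,dk,
\end{equation}
where $\Phi(k,g)=\delta_P^{1/2}(m(kg))\,\big\langle\sigma(m(kg))\,u(\kappa(kg)),\tilde u(k)\big\rangle$. For fixed $g$, the integrand is locally constant in $k$. The functions $u$ and $\tilde u$ take finitely many values, on compact open sets. So $\Phi$ is constructible as soon as the smooth coefficients of $\sigma$ are.

\begin{lemm}\label{irr}
The smooth matrix coefficients of an irreducible smooth representation of $G$ are constructible.
\end{lemm}

\begin{proof}
A smooth character of $F^\times$ is the product of an unramified character and a character of finite order. The latter is trivial on a subgroup $(F^\times)^{d}$ of $d$-th powers, which is definable and of finite index. So smooth characters of split tori are constructible.

A coefficient $\varphi$ of a supercuspidal representation is supported in $AC$, where $A$ is the split component of the centre and $C$ is compact and open. On $AC$, write $g=a(g)c(g)$ definably. Then $\varphi(g)=\omega(a(g))\varphi(c(g))$, where $\omega$ is the central character, and this is constructible. An arbitrary irreducible representation embeds in one induced from a supercuspidal representation. We conclude by \eqref{coef} and Lemma \ref{int}.
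\end{proof}

\subsection{The centre of a Bernstein component}\label{sec:bern}
We recall some facts from \cite{BD}. Fix a component $\fs$, represented by a unitary supercuspidal representation $\rho$ of a Levi subgroup $L$. From now on
\[
\Lambda=\Lambda_L,\qquad T=\cX(L).
\]
Let $W$ be the finite group of transformations of $T$ of the form $t\mapsto\eta\cdot{}^nt$, where $n\in N_G(L)$ and $\eta\in T$ satisfy ${}^n\rho\simeq\rho\otimes\eta$. Such an $\eta$ is unitary, because $\rho$ is. The pairs $(L,\rho\otimes t)$ and $(L,\rho\otimes t')$ are conjugate if and only if $t'\in Wt$. So each irreducible $\pi$ in $\fs$ has a cuspidal support $\cs(\pi)\in T/W$, and the map $\cs$ has finite fibres.

The centre of the component is $\C[T]^W$. An element $z$ acts on an irreducible $\pi$ in $\fs$ by the scalar $z(\pi)=z(\cs(\pi))$, and we let it act by zero on the other components. It also acts on $\mathcal C_c^\infty(G)$, and $\pi(zh)=z(\pi)\pi(h)$. For $\lambda\in\Lambda$, put
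\[
z_\lambda=\frac1{|W|}\sum_{w\in W}x^\lambda\circ w .
\]

\begin{prop}\label{centre}
For $h\in\mathcal C_c^\infty(G)$, the function $(\lambda,g)\mapsto(z_\lambda h)(g)$ is constructible on $\Lambda\times G$. Consequently, if $\phi$ is bounded and constructible on $G$, then
\[
\lambda\longmapsto\int_G(z_\lambda h)(g)\,\phi(g)\,dg
\]
is constructible on $\Lambda$.
\end{prop}

\begin{proof}
The functions $z_\lambda h$ are all bi-invariant under one compact open subgroup. By the Plancherel formula \cite[Th\'eor\`emes VIII.1.1 and VIII.1.2]{Waldspurger}, $(z_\lambda h)(g)$ is a fixed finite linear combination of integrals
\begin{equation}\label{planch}
\int_{\cX_u(M)}z_\lambda(t_\tau\chi)\,\Tr\big(\pi_\chi(g^{-1})\pi_\chi(h)\big)\,\mu_\tau(\chi)\,d\chi .
\end{equation}
Here $M\supset L$ is a Levi subgroup, $\tau$ is a discrete series representation of $M$ with cuspidal support $(L,\rho\otimes t_\tau)$, $\pi_\chi=\Ind_P^G(\tau\otimes\chi)$, and $\mu_\tau$ is the Plancherel density.

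The density is a product of rank-one factors. Each factor is a rational function of one variable $\chi(\beta)$, $\beta\in\Lambda_M$, with no pole on the unit circle \cite[\S V.2]{Waldspurger}. By Lemma \ref{fourier}, the bounded function $\widehat\mu_\tau(\gamma)=\int\chi(\gamma)\mu_\tau(\chi)\,d\chi$ is constructible on $\Lambda_M$.

The operator $\pi_\chi(h)$ is a finite matrix of Laurent polynomials in $\chi$. So the trace in \eqref{planch} is a finite sum of terms $\chi(\gamma)\langle\pi_\chi(g^{-1})u,\tilde u\rangle$ with $\gamma\in\Lambda_M$. Moreover, for $w\in W$ we have $x^\lambda(w(t_\tau\chi))=x^\lambda(wt_\tau)\,\chi(w^*\lambda)$, where $w^*\colon\Lambda\to\Lambda_M$ is linear. Inserting \eqref{coef} and integrating first in $\chi$, we find that \eqref{planch} is a linear combination of the functions
\[
x^\lambda(wt_\tau)\int_{K_0}\widehat\mu_\tau\big(w^*\lambda+\gamma+H_P(kg^{-1})\big)\,\Phi(k,g^{-1})\,dk .
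\]
These are constructible in $(\lambda,g)$, by Lemma \ref{irr} for $\tau$ and Lemma \ref{int}. The last assertion follows from Lemma \ref{int}, since each $z_\lambda h$ has compact support.
\end{proof}

\section{Measures on the Hermitian locus}\label{sec:measures}

\subsection{Two lemmas on moments}
For $t\in T$, put $t^\dagger=\bar t^{\,-1}$. The Hermitian dual of $\rho\otimes t$ is $\rho\otimes t^\dagger$, and the involution $\dagger$ commutes with $W$. The cuspidal supports of unitary representations therefore lie in the closed $W$-stable set
\[
T^h=\{t\in T\ :\ t^\dagger\in Wt\}.
\]
For $z\in\C[T]^W$, the formula $z^*(t)=\overline{z(t^\dagger)}$ defines an element of $\C[T]^W$, which equals $\bar z$ on $T^h$.

Define $\Log\colon T\to\Hom(\Lambda,\R)$ by $|x^\lambda(t)|=q^{\langle\lambda,\Log t\rangle}$. The group $W$ acts linearly on the target, and we fix an invariant rational inner product there. The function $r(t)=\|\Log t\|$ is invariant under $W$ and $\dagger$.

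Moments determine neither a measure on $T$ nor its support, as Cauchy's formula shows. On $T^h$ they determine both.

\begin{lemm}\label{dense}
If $C\subset T^h$ is compact, then $\C[T]$ is dense in $\mathcal C(C)$.
\end{lemm}

\begin{proof}
We may assume that $C$ is $W$-stable. The restrictions of the elements of $\C[T]^W$ separate the orbits and are stable under conjugation. So they are dense in $\mathcal C(C/W)$. Let $\varphi\in\mathcal C(C)$ and $\varepsilon>0$. On each orbit, $\varphi$ agrees with a Laurent polynomial, which is then within $\varepsilon$ of $\varphi$ on a $W$-stable neighbourhood. Patch finitely many of these polynomials with a partition of unity on $C/W$.
\end{proof}

\begin{lemm}\label{support}
Let $\mu$ be a complex measure with compact support in $T^h$. Let $R\geq0$ and $B=\{t\in T: r(t)\leq R\}$. If $|\int f\,d\mu|\leq\mathrm{const}\cdot\sup_B|f|$ for all $f\in\C[T]$, then $\mu$ is supported in $B$.
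\end{lemm}

\begin{proof}
Let $t_0\in T^h$ with $r(t_0)>R$. Choose $\lambda\in\Lambda$ such that $\langle\lambda,\Log t_0\rangle>R\|\lambda\|$. For $n\geq1$ we have $\sup_B|z_{n\lambda}|\leq q^{nR\|\lambda\|}$. On the other hand, $|W|z_{n\lambda}(t_0)$ is the $n$-th power sum of the numbers $x^\lambda(wt_0)$, so
\[
\limsup_n|z_{n\lambda}(t_0)|^{1/n}=\max_w|x^\lambda(wt_0)|>q^{R\|\lambda\|}.
\]
For a suitable $n$, the element $z=z_{n\lambda}z_{n\lambda}^*$ is thus nonnegative on $T^h$ and satisfies $z(t_0)>a$, where $a=\sup_B|z|$.

Let $g\in\C[T]$. The image of $g\mu$ under $z$ is a compactly supported measure on $[0,\infty)$. By hypothesis, its $k$-th moment is $O(a^k)$. Its Cauchy transform therefore extends holomorphically to $\{|\zeta|>a\}$, and Stieltjes inversion shows that the measure vanishes on $(a,\infty)$. Hence
\[
\int g\cdot\max(z-a,0)\,d\mu=0\qquad\text{for all } g\in\C[T].
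\]
By Lemma \ref{dense}, $\max(z-a,0)\,\mu=0$. So $t_0$ is not in the support of $\mu$.
\end{proof}

\subsection{Measures with constructible moments}
By a \emph{coset} we now mean a translate $S=s_0D_\C$ of a connected algebraic subgroup $D_\C\subset T$. Let $D$ be the maximal compact subgroup of $D_\C$. The affine space $\Log S$ has a unique point closest to the origin. So the set
\[
S_u=\{t\in S\ :\ r(t)=\min\nolimits_Sr\}
\]
is a translate of $D$, and it is Zariski dense in $S$. Write $d_St$ for its invariant probability measure. The measures attached to distinct cosets are mutually singular, and $(wS)_u=w(S_u)$ for $w\in W$.

\begin{theo}\label{toric}
Let $\mu$ be a complex measure with compact support in $T^h$ and constructible moments. Then $\mu$ is a finite sum
\[
\mu=\sum\nolimits_Sf_S\,d_St ,
\]
where each $S$ is a coset and $f_S$ is a rational function on $S$, regular on $S_u$.
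\end{theo}

\begin{proof}
The measures satisfying the hypotheses form a $\C[T]$-module. Suppose that $\mu$ is supported in a finite union of distinct cosets; at the outset, we take the single coset $T$. We argue by induction on the largest dimension $d$ of these cosets, and then on the number of those of dimension $d$. If there is no coset, then $\mu=0$. Otherwise, let $S$ be one of dimension $d$, and let $S_1,\dots,S_k$ be the other cosets.

\smallskip\emph{Clearing denominators.}
No $S_j$ contains $S$, and each $S_j$ is cut out by binomials. So there is a product $b_1$ of binomials which vanishes on every $S_j$, but not identically on $S$. The measure $b_1\mu$ is supported in $S$.

Write $\Lambda=\Lambda'\oplus\Lambda''$, where $\Lambda''$ consists of the $\lambda$ for which $x^\lambda$ is constant on $S$. Restriction identifies $\C[\Lambda']$ with $\C[S]$. Apply Lemma \ref{binom} to the moments of $b_1\mu$ on $\Lambda'$. We obtain a product $b_2$ of binomials of $\C[\Lambda']$ such that, for $b=b_1b_2$, the moments of $b\mu$ on $\Lambda'$ have finite support. Since $b\mu$ is supported in $S$, this means that there is $g\in\C[S]$ with
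\[
\int f\,b\,d\mu=\int_{S_u}f\,g\,d_St\qquad\text{for all } f\in\C[T].
\]

\emph{Locating the measure.}
Apply Lemma \ref{support} to $b\mu$, with $R=\min_Sr$. It shows that $b\mu$ is supported in $S\cap B=S_u$. A measure on a compact torus is determined by its Fourier coefficients, so $b\mu=g\,d_St$. As $b$ does not vanish identically on $S$, its zeros in $S_u$ form a null set. The restriction of $\mu$ to $\{b\neq0\}$ is therefore
\[
\mu_S=(g/b)\,d_St .
\]
In particular, $g/b$ is integrable on $S_u$.

\smallskip\emph{Subtracting it.}
In $\C[\Lambda']$, the restriction of $b$ is a unit times a product of irreducible binomials $x^\beta-c$, with $\beta$ primitive. Write $g/b=g'/b'$ in lowest terms. Suppose that a factor $x^\beta-c$ of $b'$ has a zero on $S_u$. Its zeros in $S_u$ then form a real hypersurface, which is Zariski dense in the divisor $\{x^\beta=c\}$ of $S$. This hypersurface contains a point where $g'\neq0$. Near that point, $|g'/b'|\geq\mathrm{const}\cdot|x^\beta-c|^{-1}$, which is not integrable. So $b'$ has no zero on $S_u$.

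By Lemma \ref{fourier}, $\mu_S$ has constructible moments. Being a restriction of $\mu$, it is supported in $T^h$. Hence $\mu-\mu_S$ satisfies the hypotheses of the theorem. It is supported in the union of $S_1,\dots,S_k$ and of $S\cap\{b=0\}$, and the last set is a finite union of cosets of dimension $d-1$. The induction hypothesis applies.
\end{proof}

\section{From cosets to families of representations}\label{sec:families}

\subsection{Generic irreducibility along a coset}\label{sec:generic}
Fix a coset $S=s_0D_\C$, with $s_0\in S_u$. Choose a minimal Levi subgroup $M_0\subset L$, and let $W_0$ be the Weyl group of $(G,M_0)$. The space $\mathfrak d=\Log D_\C$ lies in $\Hom(\Lambda_{M_0},\R)$. Let $M\supset L$ be the Levi subgroup whose coroots are those that annihilate $\mathfrak d$. Then
\begin{itemize}
\item $D_\C\subset\cX(M)$, but $D_\C\not\subset\cX(M')$ for every Levi subgroup $M'\supsetneq M$;
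\item the pointwise stabilizer of $\mathfrak d$ in $W_0$ is the Weyl group $W_0^M$ of $M$, since it is generated by the reflections it contains.
\end{itemize}
Fix $P$ with Levi factor $M$. Let $\sigma_1,\dots,\sigma_l$ be the irreducible smooth representations of $M$ with cuspidal support $(L,\rho\otimes s_0)$. For $t=s_0\chi\in S$, put
\[
\pi_j(t)=\Ind_P^G(\sigma_j\otimes\chi).
\]
The next lemma is a variant of the generic irreducibility theorem \cite[Th\'eor\`eme 3.2]{Sauvageot}. Its second part is the familiar unitary parabolic reduction \cite{Tadic}. We refer to \cite[Chapitre VI]{Renard} for the facts on induction and Jacquet functors used in the proof.

\begin{lemm}\label{generic}
For $t$ outside a proper Zariski closed subset of $S$, the following hold.
\begin{enumerate}[\upshape(i)]
\item The $\pi_j(t)$ are irreducible and pairwise inequivalent, and they exhaust the irreducible representations with cuspidal support $Wt$.
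\item If $t\in S_u$, then $\pi_j(t)$ is unitarizable if and only if $\sigma_j$ is.
\end{enumerate}
\end{lemm}

\begin{proof}
Fix $\sigma=\sigma_j$, and write $\sigma_\chi=\sigma\otimes\chi$. We impose two conditions on $\chi\in D_\C$.

\smallskip\emph{First condition.}
Let $M'$ be a Levi subgroup in which $M$ is maximal. By the generic irreducibility theorem, the representation of $M'$ induced from $\sigma_\chi$ is irreducible for $\chi$ in a dense Zariski open subset of $\cX(M)$. The exceptional set is stable under $\cX(M')$, which has codimension one, so it is a finite union of translates of $\cX(M')$. It meets $D_\C$ in a proper closed subset, which we remove for each $M'$.

The semisimplification of an induced representation does not depend on the parabolic subgroup. For the remaining $\chi$, the two parabolic subgroups of $M'$ with Levi factor $M$ therefore give isomorphic representations. Join $P$ to its opposite $\overline P$ by a chain of adjacent parabolic subgroups, and induce in stages. We get
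\begin{equation}\label{opp}
\Ind_P^G\sigma_\chi\simeq\Ind_{\overline P}^G\sigma_\chi .
\end{equation}

\emph{Second condition.}
We ask that no $w\in W_0\setminus W_0^M$ carry the pair $(L,\rho\otimes s_0\chi)$ to $(L,\rho\otimes s_0\chi)$ or to $(L,\rho\otimes s_0^\dagger\chi)$. If $w$ does so, it normalizes $L$, and ${}^w\chi\cdot\chi^{-1}$ lies in a fixed finite subset of $T$. Since $w$ does not fix $\mathfrak d$ pointwise, this happens only on a proper closed subset of $D_\C$.

Let $r_P$ be the normalized Jacquet functor, and put $\pi=\Ind_P^G\sigma_\chi$. The geometric lemma filters $r_P\pi$ by pieces indexed by $W_0^M\backslash W_0/W_0^M$. The trivial double coset gives $\sigma_\chi$. The irreducible subquotients of the piece attached to another double coset have cuspidal supports $w(L,\rho\otimes s_0\chi)$, with $w$ in that double coset. By the second condition:
\begin{equation}\label{multone}
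\parbox{0.84\textwidth}{among the composition factors of $r_P\pi$, counted with multiplicity, only the factor $\sigma_\chi$ from the trivial double coset can have cuspidal support $M$-conjugate to $(L,\rho\otimes s_0\chi)$ or to $(L,\rho\otimes s_0^\dagger\chi)$.}
\end{equation}

\emph{Proof of \textup{(i)}.}
Let $\pi'$ be an irreducible subrepresentation of $\pi$. By Frobenius reciprocity, $\sigma_\chi$ occurs in $r_P\pi'$. Suppose that $\pi/\pi'\neq0$. By \eqref{opp} it is a quotient of $\Ind_{\overline P}^G\sigma_\chi$, so second adjointness shows that $\sigma_\chi$ also occurs in $r_P(\pi/\pi')$. This contradicts \eqref{multone}. Thus $\pi$ is irreducible, and by \eqref{multone} it determines $\sigma$. Finally, an irreducible representation with cuspidal support $Wt$ is a subquotient of some $\pi_j(t)$, by induction in stages.

\smallskip\emph{Proof of \textup{(ii)}.}
Here $\chi$ is unitary, and one implication is clear. Suppose that $\pi$ is unitarizable. It is then isomorphic to its Hermitian dual $\Ind_P^G(\sigma^\dagger\otimes\chi)$, where $\sigma^\dagger$ is the Hermitian dual of $\sigma$. So $\sigma^\dagger\otimes\chi$ occurs in $r_P\pi$, and \eqref{multone} gives $\sigma^\dagger\simeq\sigma$. Choose a nondegenerate invariant Hermitian form on $\sigma$. Integration over $K_0$ gives such a form on $\pi$, which is definite because $\pi$ is irreducible and unitarizable. Given a vector $v$ of $\sigma$, evaluate this form on the right $K$-invariant function supported in $PK$ with value $v$ at $1$, for a small compact open subgroup $K$. The result is a positive multiple of $\langle v,v\rangle$. So the form on $\sigma$ is definite.
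\end{proof}

Let $J(S)$ be the set of $j$ for which $\sigma_j$ is unitarizable. For $j\in J(S)$, the triple $(M,\sigma_j,D)$ is a toric family, and we write $\nu_{S,j}$ for its measure.

\begin{lemm}\label{singular}
Two measures $\nu_{S,j}$ and $\nu_{S',j'}$ are either equal or mutually singular.
\end{lemm}

\begin{proof}
Suppose that they are not mutually singular. Write $\pi'(t')$, $t'\in S'_u$, for the members of the second family. For $t$ in a subset of positive measure of $S_u$, the representation $\pi_j(t)$ is equivalent to some $\pi'(t')$, and then $t'\in Wt$. So there is one $w\in W$ such that $wt\in S'_u$ and $\pi_j(t)\simeq\pi'(wt)$ on a set of positive measure. It follows that $wS_u\subset S'_u$. By symmetry the dimensions agree, and $wS_u=S'_u$. For $h\in\mathcal C_c^\infty(G)$, the traces of $\pi_j(t)(h)$ and $\pi'(wt)(h)$ are Laurent polynomials in $t$, so they agree on all of $S_u$. Hence $\pi_j(t)\simeq\pi'(wt)$ for almost every $t$, and the measures are equal.
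\end{proof}

\subsection{Proof of Theorem \ref{general}}
Let $\Pi$ be constructible, with $\cV$ and $Q$ as in Definition \ref{def:rep}. Write
\[
\Pi=\int^\oplus_{\widehat G}\pi\otimes\C^{m(\pi)}\,d\nu(\pi),\qquad m(\pi)\geq1 .
\]
The unitary dual is the countable disjoint union of the Borel sets $\widehat G_\fs$ attached to the Bernstein components. It is enough to treat one component $\fs$. Fix a compact open subgroup $K$ such that every irreducible representation in $\fs$ has nonzero $K$-fixed vectors, and let $e_K$ be the corresponding idempotent.

The map $\cs\colon\widehat G_\fs\to T^h/W$ is Borel. Its image is relatively compact, because $|z(\pi)|\leq\|ze_K\|_{L^1}$ for all $z\in\C[T]^W$ and $\pi\in\widehat G_\fs$. Given a finite complex measure $\nu'$ on $\widehat G_\fs$, let $(\nu')^\sharp$ be the $W$-invariant measure on $T$ whose image in $T/W$ is $\cs_*\nu'$. It has compact support in $T^h$, and its moments are $\int z_\lambda(\pi)\,d\nu'(\pi)$.

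\smallskip\emph{Step 1: the measure class.}
Write $Q=\sum_i\langle\cdot,v_i\rangle v_i$. The vectors $v_i$ span a dense subspace, and $\sum\|v_i\|^2<\infty$. So
\[
\nu_Q=\sum\nolimits_i\|\pi(e_K)v_i(\pi)\|^2\,\nu
\]
is a finite measure on $\widehat G_\fs$, equivalent to the restriction of $\nu$. The moments of $\nu_Q^\sharp$ are
\[
\Tr\big(\Pi(z_\lambda e_K)Q\big)=\int_G(z_\lambda e_K)(g)\,\Tr(\Pi(g)Q)\,dg .
\]
They are constructible by Proposition \ref{centre}. So Theorem \ref{toric} applies to $\nu_Q^\sharp$. Let $\mathcal S$ be a set of representatives for the $W$-orbits of the finitely many cosets that occur, and put
\[
\nu_0=\sum_{S\in\mathcal S}\ \sum_{j\in J(S)}\nu_{S,j}.
\]
For a function $\varphi$ on $\widehat G_\fs$, let $\varphi^\Sigma(t)$ be the sum of its values on the fibre $\cs^{-1}(Wt)\subset\widehat G_\fs$. Lemma \ref{generic} gives
\begin{equation}\label{fibre}
\int\varphi\,d\nu_0=\sum_{S\in\mathcal S}\int_{S_u}\varphi^\Sigma(t)\,d_St .
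\end{equation}
Let $E\subset\widehat G_\fs$ be a Borel set with $\nu_0(E)=0$. The inverse image of $\cs(E)$ in $T$ is $W$-stable, and it is Borel because $\cs$ has finite fibres. By \eqref{fibre} it is null for every $d_St$, $S\in\mathcal S$, and hence for $\nu_Q^\sharp$. So $\nu_Q(E)=0$.

Thus $\nu$ is absolutely continuous with respect to $\nu_0$ on $\widehat G_\fs$. We may now assume that $\nu=\nu_0$ there, provided we allow $m(\pi)$ to vanish.

\smallskip\emph{Step 2: the densities.}
Let $u,v\in\cV$ and $h\in\mathcal C_c^\infty(G)$, and put $\varphi_h(\pi)=\langle\pi(h)u(\pi),v(\pi)\rangle$. The moments of $(\varphi_h\nu_0)^\sharp$ are
\[
\int_G(z_\lambda h)(g)\,\langle\Pi(g)u,v\rangle\,dg,
\]
and they are constructible. On the other hand, \eqref{fibre} shows that
\[
(\varphi_h\nu_0)^\sharp=\varphi_h^\Sigma\cdot\frac1{|W|}\sum_{S\in\mathcal S}\sum_{w\in W}d_{wS}t .
\]
Compare this with Theorem \ref{toric}, recalling that distinct cosets have mutually singular measures. We see that, for $S\in\mathcal S$, the function $\varphi_h^\Sigma$ agrees almost everywhere on $S_u$ with a rational function regular on $S_u$.

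We next separate the terms of $\varphi_h^\Sigma(t)=\sum_{j\in J(S)}\varphi_h(\pi_j(t))$. Suppose that $h$ is bi-invariant under a compact open subgroup $K'\subset K_0$. In the compact picture, the spaces $V_j=\pi_j(t)^{K'}$ do not depend on $t$. The homomorphism
\[
\mathcal C_c(K'\backslash G/K')\longrightarrow\bigoplus\nolimits_{j\in J(S)}\End(V_j)
\]
depends polynomially on $t$. It is onto for generic $t$, by Lemma \ref{generic}(i) and the density theorem. Choose $h_1,\dots,h_n$ whose images form a basis for one value of $t$, and fix $j$. Cramer's rule gives rational functions $a_1,\dots,a_n$ on $S$ such that $\sum_ka_k(t)\,\pi_i(t)(h_k)$ equals $\pi_j(t)(h)$ for $i=j$, and vanishes for $i\neq j$. Therefore
\begin{equation}\label{rational}
\varphi_h(\pi_j(t))=\sum\nolimits_ka_k(t)\,\varphi_{h_k}^\Sigma(t)
\end{equation}
agrees almost everywhere on $S_u$ with a rational function.

The density attached to two vectors $\Pi(h)u$ and $\Pi(h')v$ is $\varphi_{h'^**h}$, so it is rational. When $u=v$ and $h=h'$, all the terms of $\varphi^\Sigma_{h^**h}$ are nonnegative and their sum is essentially bounded. By the Cauchy--Schwarz inequality, all these densities are essentially bounded.

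\smallskip\emph{Step 3: the multiplicities.}
Let $(u_i)$ be a sequence in $\cV$ that is dense in $\cH$. For almost every $\pi$, the vectors $\pi(e_K)u_i(\pi)$ span a dense subspace of $\pi^K\otimes\C^{m(\pi)}$. Hence
\[
m(\pi)\dim\pi^K=\sup_n\ \operatorname{rank}\big(\langle\pi(e_K)u_i(\pi),u_k(\pi)\rangle\big)_{1\leq i,k\leq n}.
\]
Take $\pi=\pi_j(t)$. By \eqref{rational}, each of these matrices has rational entries, so its rank is almost everywhere constant on $S_u$. The number $\dim\pi_j(t)^K$ is constant and nonzero. So $m$ is constant $\nu_{S,j}$-almost everywhere.

Discard the families on which $m=0$, and keep one family for each of the remaining distinct measures $\nu_{S,j}$. By Lemma \ref{singular}, these measures are mutually singular, and removing repetitions only multiplies the densities by constants. This proves Theorem \ref{general}.\qed

\part{Algebraic actions, $C^*$-blocks and discrete series}\label{part2}

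\section{Constructibility for algebraic actions, induction and restriction}

\subsection{Cyclic representations, restrictions and tensor products}
In this paragraph, the groups are arbitrary linear algebraic groups over $F$.

\begin{lemm}\label{cyclic}
Let $\Pi$ be a unitary representation of $H$ with a cyclic vector $v$ such that $\phi(g)=\langle\Pi(g)v,v\rangle$ is constructible. Then $\Pi$ is constructible.
\end{lemm}

\begin{proof}
Take for $\cV$ the span of $\Pi(H)v$. Let $dy$ be the finite measure on $H$ given by \eqref{chart}, and put
\[
Q=\int_H\langle\cdot,\Pi(y)v\rangle\,\Pi(y)v\,dy .
\]
This operator is positive and of trace class. If $Qu=0$, the continuous function $y\mapsto\langle u,\Pi(y)v\rangle$ vanishes almost everywhere, so $u=0$. Finally, $\Tr(\Pi(g)Q)=\int_H\phi(y^{-1}gy)\,dy$ is constructible by Lemma \ref{int}.
\end{proof}

The character $\psi$ of $F$ is therefore constructible. So is every irreducible unitary representation of a connected reductive group. Indeed, its smooth vectors form an irreducible smooth representation \cite{BernsteinI}, and Lemma \ref{irr} applies. In that case $\cV$ is the space of smooth vectors.

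\begin{lemm}\label{operations}
Constructibility is preserved by tensor products, and by pull-back along algebraic homomorphisms.
\end{lemm}

\begin{proof}
For a tensor product, use $\cV\otimes\cV'$ and $Q\otimes Q'$. For a pull-back, keep $\cV$ and $Q$.
\end{proof}

\subsection{Algebraic actions and induction}
Let $\mathbf X$ be a smooth $\mathbf G$-variety, and let $\Omega\subset X$ be a definable, open, $G$-stable subset. Equip $\Omega$ with the measure $dx$ of \eqref{chart}. The Jacobian $J(g,x)=d(gx)/dx$ is the absolute value of a definable function.

Let $\mathbf H$ be a linear algebraic group, let $c\colon G\times\Omega\to H$ be a definable cocycle, and let $(\xi,\cH_\xi)$ be a unitary representation of $H$. The formula
\[
(\Pi(g)f)(gx)=J(g,x)^{-1/2}\,\xi(c(g,x))\,f(x)
\]
defines a unitary representation of $G$ on $L^2(\Omega)\otimes\cH_\xi$.

\begin{prop}\label{induced}
If $\xi$ is constructible, then so is $\Pi$.
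\end{prop}

\begin{proof}
Let $\cV_\xi$ and $Q_\xi$ be as in Definition \ref{def:rep}. Let $\cV_\Omega$ be the space of square-integrable constructible functions on $\Omega$. It contains the characteristic functions of compact open sets, so it is dense in $L^2(\Omega)$. For $f,f'\in\cV_\Omega$ and $u,u'\in\cV_\xi$, we have
\begin{equation}\label{indcoef}
\langle\Pi(g)(f\otimes u),f'\otimes u'\rangle=\int_\Omega J(g,x)^{1/2}f(x)\,\overline{f'(gx)}\,\langle\xi(c(g,x))u,u'\rangle\,dx .
\end{equation}
The integral converges absolutely by the Cauchy--Schwarz inequality, and it is constructible by Lemma \ref{int}. So we can take $\cV=\cV_\Omega\otimes\cV_\xi$.

If $\mathbf X$ has dimension zero, take $Q=1\otimes Q_\xi$. Otherwise, view $\Omega$ as a subset of $\fo^n$ through \eqref{chart}, and give $\fo^n$ the supremum norm. Put
\[
Q_\Omega=\sum_{k\geq1}(q^{1-k}-q^{-k})\sum_{B}\langle\cdot,1_{B\cap\Omega}\rangle\,1_{B\cap\Omega},
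\]
where $B$ runs through the closed balls of radius $q^{-k}$. This operator is positive, with trace $\operatorname{vol}(\Omega)$. It is injective, since the functions $1_{B\cap\Omega}$ span a dense subspace. Its kernel function is $1-\|x-x'\|$. Take $Q=Q_\Omega\otimes Q_\xi$. Summing \eqref{indcoef}, with dominated convergence, we get
\[
\Tr(\Pi(g)Q)=\int_\Omega J(g,x)^{1/2}\,\big(1-\|gx-x\|\big)\,\Tr\big(\xi(c(g,x))Q_\xi\big)\,dx .
\]
This is constructible by Lemma \ref{int}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Theorem \ref{general} and Lemma \ref{operations}, it is enough to show that the representations (a)--(c) are constructible.

For (a), apply Proposition \ref{induced} with $\Omega=X$ and $H$ trivial. A locally constant, compactly supported half-density is $f(x)\,dx^{1/2}$ with $f\in\cV_X$, and it is a smooth vector. So it belongs to $\Pi(\mathcal C_c^\infty(G))\cV$.

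For (b), the inducing representation is constructible by Lemmas \ref{cyclic} and \ref{operations}. Take $\Omega=G/H$, which is open and definable in $(\mathbf G/\mathbf H)(F)$. By (D1), there is a definable section $s\colon\Omega\to G$. Apply Proposition \ref{induced} to the cocycle $c(g,x)=s(gx)^{-1}g\,s(x)$.

Case (c) follows from Lemmas \ref{cyclic} and \ref{operations}, with $\cV$ the space of $G'$-smooth vectors.\qed

\section{$C^*$-blocks, discrete series and exponents}

\subsection{Proof of Theorem \ref{blocks}}
The algebra $\mathcal C_c^\infty(G)$ is the algebraic direct sum of its Bernstein ideals. So $C^*_\Pi(G)$ is the $C^*$-algebraic direct sum of the closures of their images. Let $h$ belong to the ideal attached to $\fs$. In the compact picture, $x\mapsto\pi_x(h)$ is a norm-continuous field of finite-rank operators on $\mathcal O_\fs$. By \eqref{decomp},
\[
\|\Pi(h)\|=\operatorname*{ess\,sup}_{x\in\mathcal O_\fs}\|\pi_x(h)\|=\sup_{x\in\mathcal O_\fs}\|\pi_x(h)\| .
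\]
The Fourier transform therefore identifies the summand attached to $\fs$ with a closed subalgebra $\mathcal A$ of the algebra $\mathcal B=C^*_\Pi(G;\fs)$ defined in the statement.

The algebra $\mathcal B$ is liminal, as a subalgebra of $\mathcal C(\mathcal O_\fs,\mathfrak K)$. Each of its irreducible representations is contained in the evaluation at some point \cite[2.10.2]{Dixmier}. For $x,y\in\mathcal O_\fs$, the definition of $\mathcal B$ shows that $\mathcal A$ and $\mathcal B$ have the same commutant on $\cH_x\oplus\cH_y$. So irreducible representations of $\mathcal B$ remain irreducible on $\mathcal A$, and inequivalent ones remain inequivalent. The Stone--Weierstrass theorem for postliminal algebras \cite[11.1.6]{Dixmier} gives $\mathcal A=\mathcal B$. The description of the spectrum follows.\qed

\smallskip
The support of $\Pi$ in $\widehat G_\fs$ is thus a finite union of closed sets, one for each family. In particular, an irreducible subrepresentation of $\Pi$ is isolated in the support, unless it is a summand of a member of some family in $\mathcal T(\Pi)$ with $\dim D>0$.

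\subsection{Proof of Corollary \ref{discrete}}
The map $\mathbf X\to\mathbf G/\mathbf H\mathbf Z$ is a $\mathbf Z$-torsor. So $Z$ acts freely and properly on $X$, and $L^2(X)$ restricts to a multiple of the regular representation of $Z$.

Let $\Theta=(M,\sigma,D)$ occur in \eqref{decomp}. The group $Z$ acts on $\pi_\chi$ by $\omega_\sigma\chi|_Z$, where $\omega_\sigma$ is the character by which it acts on $\sigma$. The image of the Haar measure of $D$ under $\chi\mapsto\omega_\sigma\chi|_Z$ must be absolutely continuous on $\widehat Z$. Since $\cX_u(Z)$ is the identity component of $\widehat Z$, and is open, the map $D\to\cX_u(Z)$ is surjective.

Disintegrating the Haar measure along this map, we get $\nu_\Theta=\int_{\widehat Z}\nu_{\Theta,\omega}\,d\omega$. Here $\nu_{\Theta,\omega}$ is the image of an invariant measure on the fibre over $\omega$, which is empty or a translate of the kernel. By the uniqueness of the decomposition over $\widehat Z$, we have
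\[
L^2(X,\omega)\simeq\bigoplus_\Theta m_\Theta\int^\oplus\pi\,d\nu_{\Theta,\omega}(\pi)\qquad\text{for almost every }\omega .
\]
If the kernel is finite, then $\nu_{\Theta,\omega}$ has finite support, and the term is discrete. If the kernel has positive dimension, then $\nu_{\Theta,\omega}$ has no atoms, because $\chi\mapsto\cs(\pi_\chi)$ has finite fibres. The term then has no irreducible subrepresentation.\qed

\subsection{Rationality of the exponents}
For real spherical spaces, Kr\"otz, Kuit, Opdam and Schlichtkrull \cite{KKOS} proved that the infinitesimal characters of the discrete series lie in a lattice. Our proof yields a statement in the same direction, for the whole spectrum of any variety.

Let $\Gamma=\{c\in\C^\times:|c|\in q^\Q\}$. Call a component $\fs$ \emph{rational} if, in \eqref{planch}, the vectors $\Log t_\tau$ lie in $\Hom(\Lambda,\Q)$ and the nonzero poles of the rank-one factors of $\mu_\tau$ lie in $\Gamma$. This is a condition on the tempered dual alone. For instance, the formulas of \cite{AP} show that it holds for every component of $\mathrm{GL}(n,F)$.

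\begin{prop}
Let $\mathbf X$ be a smooth $\mathbf G$-variety, and assume that $\fs$ is rational. If $\pi\in\widehat G_\fs$ lies in the support of $L^2(X)$ and $\cs(\pi)=Wt$, then $\Log t\in\Hom(\Lambda,\Q)$.
\end{prop}

\begin{proof}
Consider the constructible functions whose bases all lie in $\Gamma$. The proofs of Lemmas \ref{sum} and \ref{int} preserve this class. It contains the function $\Tr(\Pi(g)Q)$ of Proposition \ref{induced} for $\Pi=L^2(X)$. Since $\fs$ is rational, it also contains the coefficients of the representations $\tau$, the functions $\widehat\mu_\tau$, and the functions $\lambda\mapsto x^\lambda(wt_\tau)$. So it contains the moments of $\nu_Q^\sharp$.

Now run the induction of Theorem \ref{toric} within this class, using only cosets $S$ for which $\Log S$ is a rational affine subspace. The binomials of $b_1$ have their constants in $\Gamma$, and so do those of $b_2$, by the proof of Lemma \ref{binom}. As $\Gamma$ is stable under extraction of roots, the components of $S\cap\{b=0\}$ are cosets of the same kind, and the moments of $\mu_S$ stay in the class. Thus $\Log S$ is rational for every $S\in\mathcal S$. Its point closest to the origin is rational too, because the inner product is. By Theorem \ref{blocks}, $Wt$ meets one of the sets $S_u$.
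\end{proof}

\end{document}
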